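\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\proof}[1]{\noindent{\bf Proof#1:\ }}
\newcommand{\QED}{\hfill{\bf QED}\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Infinitely generated symplectic mapping class groups\\ of rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M_n$ be the blow-up of $\CP^2$ at $n\ge 10$ points, with a symplectic form in the reduced class $(\la_0\,|\,\la_1,\dots,\la_n)$. We show that its symplectic Torelli group maps onto a free abelian group of infinite rank when $\la_{10}\ge 3(3\la_0-\la_1-\dots-\la_9)$, and that its abelianization is finitely generated otherwise. In the first case the group is generated neither by squared Dehn twists nor by the monodromy of the algebraic family of blow-ups. Thus Donaldson's question has a negative answer for rational surfaces, and ten is the least number of points for which this happens. The new symplectomorphisms come from knotted symplectic tori, all in one homology class. They are detected by counting holomorphic tori in families, one knot type at a time.
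\end{abstract}

\section{Introduction}

Let $M_n=\CP^2\#\,n\overline{\CP}{}^2$, with its usual homology basis $H,E_1,\dots,E_n$. We identify homology with cohomology and write $(\la_0\,|\,\la_1,\dots,\la_n)$ for the class $u=\la_0H-\sum\la_iE_i$. This class is {\em reduced} if
$$
\la_1\ge\dots\ge\la_n>0,\qquad \la_0\ge\la_1+\la_2+\la_3.
$$
For $n\ge3$, every symplectic form on $M_n$ is diffeomorphic to one in a reduced class. Every reduced class of positive square contains a symplectic form, which is unique up to diffeomorphism \cite{M,LL,KK}. We denote by $G_u$ the group of symplectomorphisms of this form that act trivially on homology, and by $\Ga_u=\pi_0(G_u)$ the {\em symplectic Torelli group}. It has finite index in the full symplectic mapping class group.

Gromov \cite{G}, Abreu \cite{Ab} and Abreu--McDuff \cite{AM} studied $G_u$ for $S^2\times S^2$ and $M_1$ through its action on the space of almost complex structures. That space is stratified according to the holomorphic spheres of negative square, and each stratum contains an integrable structure. Later calculations \cite{LP,Se,Ev,ALLP,AKP} support the expectation that the symplectomorphism group of a rational surface is governed by its complex moduli. For $\pi_0$, one form of this expectation is a question of Donaldson (see \cite{SS,LLW}): is the symplectic Torelli group generated by squared Dehn twists in Lagrangian spheres?

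Li--Li--Wu \cite{LLW} proved that the answer is yes for {\em positive} rational surfaces, those with $c_1\cdot u>0$. These include all symplectic forms on $M_n$ for $n\le 9$. We consider all the remaining forms. Put
$$
F=3H-E_1-\dots-E_9,\qquad \de=u\cdot F=3\la_0-\la_1-\dots-\la_9 .
$$
The number $\de$ is positive, because $F^2=0$. Let $\Z^\infty$ be the free abelian group of countably infinite rank.

\begin{thm}\label{main}
Let $u$ be a reduced symplectic class on $M_n$, where $n\ge10$.
\begin{itemize}
\item[(i)] If $\la_{10}\ge3\de$, there is a surjective homomorphism $\Ga_u\to\Z^\infty$ that vanishes on every squared Dehn twist.
\item[(ii)] If $\la_{10}<3\de$, then $\Ga_u$ is the normal closure of finitely many elements.
\end{itemize}
In particular, the abelianization of $\Ga_u$ is finitely generated if and only if $\la_{10}<3\de$.
\end{thm}

For example, (i) applies to the class $(43\,|\,14,\dots,14,9)$ on $M_{10}$. For each $n\ge10$ it also applies to a nonempty open set of classes for which there are no Lagrangian spheres at all.

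\begin{cor}\label{conseq}
Suppose that $\la_{10}\ge3\de$.
\begin{itemize}
\item[(i)] The symplectic mapping class group of $(M_n,u)$ is not finitely generated. Every element of $G_u$ is smoothly isotopic to the identity.
\item[(ii)] The fundamental group of the space of symplectic forms in class $u$ maps onto $\Z^\infty$. So does that of the space of symplectic embeddings of disjoint balls of capacities $\la_1,\dots,\la_n$ into $\CP^2$ with lines of area $\la_0$.
\item[(iii)] Let $u$ be integral, and let $U$ be the space of configurations of $n$ points of $\CP^2$ on whose blow-up $u$ is ample. Then the normal closure of the image of the monodromy $\pi_1(U)\to\Ga_u$ has infinite index. The space $U$ is nonempty, for instance, when $u=(82\,|\,27,\dots,27,9)$.
\end{itemize}
\end{cor}

Our methods also extend the calculations of \cite{LLW} well beyond the positive classes. Say that two reduced classes lie in the same {\em face} if equality holds for both in the same inequalities $\la_i\ge\la_{i+1}$, $\la_0\ge\la_1+\la_2+\la_3$.

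\begin{thm}\label{stable}
If $\la_{10}<\de$, that is, if $\la_1+\dots+\la_{10}<3\la_0$, then $\Ga_u\cong\Ga_{u^+}$ for a positive class $u^+$ in the same face as $u$.
\end{thm}

We do not calculate $\Ga_u$ when $\la_{10}\ge\de$, and in Theorem~\ref{main}(ii) we prove only normal generation.

Here is the mechanism behind Theorem~\ref{main}. The almost complex structures that admit a holomorphic torus of square $-1$ in a given class form a stratum of codimension two. This stratum disappears when the area of the class drops to zero, and a small loop around it then gives a symplectomorphism. The class $3F-E_{10}$ has area $3\de-\la_{10}$. Because tori in the class $3F$ can be knotted, its stratum has infinitely many components, even modulo diffeomorphisms. We show that all but finitely many of the resulting knot types have their own linking number.

The main point is compactness. A sequence of tori in the class $3F$ may converge to a triple cover. We show in \S\ref{ss:triple} that this happens for only one value of our knot invariant.

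Several ingredients are due to others. Detecting families of symplectic forms by curves of nonpositive area goes back to Kronheimer \cite{K}, and the relation with strata is explained in \cite{AM}. The symplectomorphisms attached to tori of square $-1$ are the {\em elliptic twists} of Shevchishin--Smirnov \cite{ShS}. Knotting symplectic tori by braiding is due to Fintushel--Stern \cite{FS2}, and our analysis of multiple covers follows the idea of Taubes \cite{T}. Infinitely generated symplectic Torelli groups were found for K3 surfaces and blow-ups of tori by Sheridan--Smith \cite{SS} and Smirnov \cite{Sm1,Sm2}. Those examples use infinitely many homology classes. Here one class suffices.

\section{Almost complex structures on $M_n$}

In this section we list the curves of negative square that occur in small families, and show that they determine which classes contain taming forms.

All symplectic forms have canonical class $K=-3H+\sum E_i$, and $\Cc$ denotes the set of their classes. All almost complex structures are smooth and are tamed by such a form. The set $\Cc$ is open, and its elements have positive square and are positive on exceptional classes \cite{LL}. By the light cone lemma they are also positive on every holomorphic curve of nonnegative square. We say that $u$ {\em tames} $J$ if some symplectic form in the class $u$ does.

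\subsection{Generic families}

A simple curve of genus $g$ in class $A$ has index $2(c_1(A)+g-1)$. Call a family $J_b$, $b\in B$, {\em generic} if the parametrized moduli spaces of simple curves, and of pairs of distinct simple curves, are cut out transversally \cite{MS}. We only use bases of dimension at most $3$. Then no simple curve has index less than $-2$, and each $J_b$ has at most one simple curve of index $-2$. We call this its {\em special curve}. Special curves do not occur if $\dim B\le1$, and occur for countably many $b$ if $\dim B=2$.

The adjunction inequality is $A^2\ge c_1(A)+2g-2$, with equality exactly for embedded curves. It gives the following.

\begin{lemma}\label{neg}
In a generic family, a simple curve of negative square is embedded. It is an exceptional sphere, a special sphere of square $-2$, or a special torus of square $-1$.
\end{lemma}

The Cremona group is generated by the reflections in the simple roots $\alpha_0=H-E_1-E_2-E_3$ and $\alpha_i=E_i-E_{i+1}$. Its elements are induced by diffeomorphisms. Put
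$$
A_m=mF-E_{10},\qquad m\ge1 .
$$

\begin{lemma}\label{classes}
Let $A$ be the class of a symplectic torus of square $-1$ in $M_n$, $n\ge3$. Then $n\ge10$, and $A$ is Cremona equivalent to some $A_m$. Moreover $u\cdot A\ge m\de-\la_{10}$ for every reduced class $u$.
\end{lemma}

\proof{}
Choose $J$ making the torus holomorphic. Each Cremona image of $H$ or $E_i$ is represented by a $J$-holomorphic stable map of genus zero, and so meets $A$ nonnegatively.

Repeatedly reflect $A$ in a simple root that it meets negatively. No step increases $u\cdot A$. The process stops, since reflection in $\alpha_0$ lowers the nonnegative integer $A\cdot H$. We reach a class $(a\,|\,a_1,\dots,a_n)$ with $a_1\ge\dots\ge a_n\ge0$ and $t=a-a_1-a_2-a_3\ge0$. By adjunction,
$$
\sum a_i^2=a^2+1,\qquad\sum a_i=3a+1 .
$$
Combine the two inequalities
\begin{align*}
a^2+1&\le a_1^2+a_2^2+a_3(3a+1-a_1-a_2),\\
a(a-3a_3)&\ge(a_1+a_2+a_3)(a_1+a_2-2a_3)+ta
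\end{align*}
to get $2(a_1a_2-a_3^2)+ta+1\le a_3$. This forces $t=0$ and $a_1=a_2=a_3=m\ge1$. Then $\sum a_i=9m+1$ and $\sum a_i(m-a_i)=m-1$. If $m=1$, exactly ten of the $a_i$ equal $1$. If $m>1$, exactly one $a_i$ lies strictly between $0$ and $m$, and it is congruent to $1$ modulo $m$. In either case the class is $A_m$.
\QED

\subsection{The tame cone}

The next result is a Nakai--Moishezon criterion. For $n\le9$ and compatible forms see Zhang \cite{Z}. The proof uses Sullivan's duality \cite{Su} and a case of Siu's decomposition theorem (compare \cite{El}), which we prove directly.

\begin{prop}\label{NM}
If $u\in\Cc$ is positive on every irreducible $J$-holomorphic curve, then $u$ tames $J$.
\end{prop}

Fix a Hermitian metric, and identify each complex tangent line $\xi$ with its unit bivector. A {\em positive cycle} is a closed current $R(\alpha)=\int\alpha(\xi)\,d\mu(\xi)$, where $\mu$ is a finite positive measure on the bundle of complex lines.

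\begin{lemma}\label{siu}
Let $C$ be an irreducible $J$-holomorphic curve and $R$ a positive cycle.
\begin{itemize}
\item[(i)] If $R$ has no mass over $C$, then $R\cdot C\ge0$.
\item[(ii)] In general, the part of $R$ over $C$ is a nonnegative multiple of the current $[C]$.
\end{itemize}
\end{lemma}

\proof{}
Let $h:\Sigma\to M_n$ be a simple parametrization of $C$. Choose a smooth family of maps $h_y$, for small $y\in\R^p$, with $h_0=h$ and with two properties. First, $y\mapsto h_y(\zeta)$ is a submersion for every $\zeta\in\Sigma$. Second, every $h_y$ is $J$-holomorphic on a fixed neighborhood $V$ of the critical points of $h$. To construct it, use the implicit function theorem near each critical point to get a family of holomorphic discs whose values at that point give a submersion. Cut these deformations off, and add further deformations supported outside $V$.

Average the currents $h_y[\Sigma]$ against $\rho^{-p}\theta(y/\rho)\,dy$, where $\theta\ge0$ is a bump function of mass one with $\theta(0)>0$. The result is a smooth closed form $\tau_\rho$ dual to $C$, supported within distance $\kappa\rho$ of $C$. Here $\kappa$ denotes various constants independent of $\rho$.

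Let $\xi\subset T_xM_n$ be a complex line, and $P$ the projection to $T_xM_n/\xi$. By the coarea formula, $\tau_\rho(\xi)$ is the integral of
$$
\rho^{-p}\,\theta(y/\rho)\,\det(P\circ dh_y)
=\rho^{-p}\,\theta(y/\rho)\left(|P\partial h_y|^2-|P\bar\partial h_y|^2\right)
$$
over the $(p-2)$-manifold $\{(y,\zeta):h_y(\zeta)=x\}$, with respect to a density that is bounded above and below. The determinant is nonnegative for $\zeta\in V$, and is at least $-\kappa\rho^2$ elsewhere. Outside $V$ the map $h$ is an immersion, so that part of the domain of integration has volume at most $\kappa\rho^{p-2}$. Hence
\begin{equation}\label{lower}
\tau_\rho(\xi)\ge-\kappa .
\end{equation}
Since $R\cdot C=R(\tau_\rho)$, letting $\rho\to0$ proves (i).

Now take a small chart $(z,w)$ at a smooth point of $C$, in which $C=\{w=0\}$. Let $|dw|_\xi$ be the norm of the restriction of $dw$ to $\xi$. If $|w(x)|\le\epsilon\rho$, for a small fixed $\epsilon$, the determinant above is at least $|dw|_\xi^2/\kappa-\kappa\rho^2$. The part of the domain on which $\theta\ge\theta(0)/2$ has volume at least $\rho^{p-2}/\kappa$. Therefore $\tau_\rho(\xi)\ge\rho^{-2}|dw|_\xi^2/\kappa-\kappa$ there. As $R(\tau_\rho)$ is constant, this and (\ref{lower}) give, within the chart,
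\begin{equation}\label{tilt}
\int_{|w|\le\epsilon\rho}|dw|_\xi^2\,d\mu\le\kappa\rho^2 .
\end{equation}
In particular, $\mu$-almost every line over the smooth part of $C$ is tangent to $C$.

Let $\chi_\rho(w)$ be a cutoff that equals $1$ for $|w|\le\epsilon\rho/2$ and $0$ for $|w|\ge\epsilon\rho$. For a $1$-form $\beta$ supported in the chart, (\ref{tilt}) and the Cauchy--Schwarz inequality give
$$
|R(\chi_\rho\,d\beta)|=|R(d\chi_\rho\wedge\beta)|\le\kappa\,\mu\{0<|w|\le\epsilon\rho\}^{1/2}\longrightarrow0 .
$$
So the part of $R$ over $C$ is closed along the smooth part of $C$. That part is connected, and hence the current is a constant multiple of $[C]$ there.

Finally, $R$ has no mass over a single point. To see this, take a local primitive $\beta$ of a taming form that vanishes at the point, and cut it off at radius $\rho$. The term $d\chi\wedge\beta$ is bounded and is supported on an annulus whose mass tends to zero. This proves (ii).
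\QED

\proof{ of Proposition \ref{NM}}
Suppose that $u$ does not tame $J$. By the Hahn--Banach theorem there is a nonzero positive cycle $R$ with $R\cdot u\le0$. Since $\Cc$ and the set of taming classes are open, we can write $u=u'+v$, where $u'$ is a small taming class and $v\in\Cc$ is rational. Large integral multiples of $v$ have nonzero Gromov invariant \cite{M,LL}. Hence $v$ is a positive combination of irreducible $J$-holomorphic curves $C_i$.

By Lemma~\ref{siu}, $R=\sum r_i[C_i]+R'$, where $r_i\ge0$ and $R'$ is a positive cycle with $R'\cdot C_i\ge0$ for all $i$. Then
$$
R\cdot u=\sum r_i\,(u\cdot C_i)+R'\cdot u'+R'\cdot v>0,
$$
which is a contradiction.
\QED

\begin{cor}\label{tame}
Let $J_b$ belong to a generic family and let $u\in\Cc$. Then $u$ tames $J_b$, unless $J_b$ has a special curve $C$ with $C^2<0$ and $u\cdot C\le0$.
\end{cor}

Taming is an open and convex condition. So if $u$ tames every member of a family, a partition of unity gives a smooth family of taming forms in the class $u$, and this family is unique up to homotopy.

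\section{Knotted tori}

We now show that symplectic tori in the classes $F$ and $2F$ are essentially unique, while those in the class $3F$ are not. Write $E(1)$ for $M_9$ with an elliptic fibration, $f$ for a smooth fiber, and $\Nn(\cdot)$ for an open tubular neighborhood.

\subsection{Tori of low degree}

Two symplectic surfaces in $M_n$ are {\em deformation equivalent} if, after a homologically trivial diffeomorphism, they are joined by a path of surfaces that are symplectic for a path of symplectic forms.

\begin{lemma}\label{low}
\begin{itemize}
\item[(i)] If $T\subset M_9$ is a symplectic torus in the class $F$, then $(M_9,T)$ is diffeomorphic to $(E(1),f)$.
\item[(ii)] For $m=1,2$, the symplectic tori in the class $A_m$ on $M_n$ fall into finitely many deformation classes.
\end{itemize}
\end{lemma}

\proof{}
Choose $J$ generic among the structures that make the torus holomorphic. All simple spheres are then regular, so the $E_i$ are represented by disjoint embedded spheres. Perturb these to meet the torus transversally, positively and orthogonally, and blow them down. The torus becomes an irreducible symplectic surface of genus one in $\CP^2$, which meets each ball in at most two complex linear discs. It is a smooth cubic in (i) and for $m=1$. For $m=2$ it is a sextic with nine positive nodes.

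Each of these surfaces is unique up to symplectic isotopy, by Sikorav \cite{Si} for the cubic and by Shevchishin's theorem on nodal curves of genus at most four \cite{Sh} for the sextic. Shrinking the balls deforms the original pair, and small balls can be carried along an isotopy. The centers that lie on the smooth part of the surface, or off the surface, vary in a connected space. The only remaining choice is the matching of the nodes with $E_1,\dots,E_9$. This proves (ii). For (i), place the nine centers at the base points of a pencil of cubics.
\QED

\subsection{A knot invariant}

Let $W=E(1)\setminus\Nn(f)$. This manifold is simply connected, and every orientation preserving diffeomorphism of $\partial W=T^3$ extends over it \cite[\S8.3]{GS}. So for an embedded torus $T\subset M_9$ of square zero, the oriented manifold
$$
Z(T)=(M_9\setminus\Nn(T))\cup W
$$
does not depend on the gluing. It is simply connected, with Euler number $24$ and signature $-16$, so $b^+=3$. Define
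$$
s(T)=\sum_{\mathfrak s}\left|SW_{Z(T)}(\mathfrak s)\right|,
$$
the sum of the absolute values of its Seiberg--Witten invariants. This integer depends only on the oriented diffeomorphism type of $(M_9,T)$.

Let $\beta$ be a braid on three strands whose closure $\widehat\beta\subset S^1\times D^2$ is a knot. Identify $\Nn(f)$ symplectically with a product $S^1\times S^1\times D^2$, and set $T_\beta=S^1\times\widehat\beta$. This is a symplectic torus in the class $3F$, because the area form of $D^2$ vanishes on it.

\begin{lemma}\label{braids}
If $\beta=\sigma_1\sigma_2$, then $s(T_\beta)=3$. If $\beta=(\sigma_1\sigma_2^{-1})^k$ with $3\nmid k$, then $s(T_\beta)\to\infty$ as $k\to\infty$.
\end{lemma}

\proof{}
Let $L\subset S^3$ be the union of $\widehat\beta$ and the braid axis. Then
$$
Z(T_\beta)=W\cup\left(S^1\times(S^3\setminus\Nn(L))\right)\cup W
$$
is the link surgery manifold of Fintushel--Stern. By \cite[\S3]{FS1}, its Seiberg--Witten series is the symmetrized Alexander polynomial $\Delta_L(t,x)$. The variables are the exponentials of twice the classes of the two tori $S^1\times(\mbox{meridian})$.

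These two classes are independent in $H_2(Z(T_\beta))$. Indeed $H_2(\partial W)\to H_2(W)$ is injective, so by Mayer--Vietoris the second homology of the middle piece injects. Hence $s(T_\beta)$ is the sum of the absolute values of the coefficients of $\Delta_L$.

By Morton's formula \cite{Mo}, $\Delta_L=\det(I-xB_\beta(t))$ up to a unit, where $B_\beta$ is the reduced Burau matrix. For $\sigma_1\sigma_2$ this is $1+tx+t^2x^2$. For $\beta=(\sigma_1\sigma_2^{-1})^k$, the coefficient of $x$ at $t=-1$ is minus the trace of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^k$, and this trace tends to infinity.
\QED

\subsection{Tori near a triple cover}\label{ss:triple}

\begin{prop}\label{triple}
Let $J_j\to J$ smoothly on $M_9$, and let $T$ be an embedded $J$-holomorphic torus in the class $F$. Suppose that embedded $J_j$-holomorphic tori $T_j$ have parametrizations that converge smoothly to an unbranched triple cover $\varphi:\widetilde T\to T$. Then $s(T_j)=3$ for large $j$.
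\end{prop}

\proof{}
Identify a neighborhood of $T$ with its complex normal bundle $N$, which has degree zero. For large $j$, the torus $T_j$ is the graph of a section $\xi_j$ of $\varphi^*N$, and $\xi_j\to0$ smoothly. The cover is cyclic. Let $g$ denote the action of a generating deck transformation on sections.

A graph is $J_j$-holomorphic when it satisfies a first order elliptic equation pulled back from $T$. Both $\xi_j$ and $g\xi_j$ are solutions. Their difference $\eta_j=\xi_j-g\xi_j$ is nonzero, and it satisfies a linear equation whose coefficients converge to those of $\varphi^*D$. Here $D$ is the real linear normal Cauchy--Riemann operator of $T$. By elliptic estimates, a subsequence of $\eta_j/\|\eta_j\|_{L^2}$ converges smoothly to a section $\eta\ne0$ with
$$
(\varphi^*D)\eta=0,\qquad\eta+g\eta+g^2\eta=0 .
$$
It suffices to prove the proposition for such a subsequence.

The second equation shows that $\eta$ and $g\eta$ are linearly independent over $\R$. A nonzero solution of a real linear Cauchy--Riemann equation has only positive zeros, and so in degree zero it has none. Therefore $\eta$ and $g\eta$ are independent at every point. It follows that, for large $j$, the three points of $T_j$ in each fiber of $N$ are not collinear.

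Write $\xi_j=\xi^0+\xi^++\xi^-$, where $g\xi^0=\xi^0$ and $g\xi^\pm=e^{\pm2\pi i/3}\xi^\pm$. The signed area of the triangle of three points is proportional to $|\xi^+|^2-|\xi^-|^2$. So one of $|\xi^\pm|$ is larger than the other everywhere. Scaling the smaller one and $\xi^0$ to zero is an isotopy. In a trivialization $N=T^2\times\mathbb C$, it carries $T_j$ to a surface $\{w^3=q(x,y)\}$, where $q$ vanishes nowhere.

The homotopy class of $q$ lies in $H^1(T^2;\Z)$. It is nonzero modulo $3$, because the surface is connected. Changing the trivialization adds to it an arbitrary multiple of $3$, and $SL_2(\Z)$ is transitive on the nonzero classes modulo $3$. So after an orientation preserving diffeomorphism of $T^2\times D^2$ the surface is $\{w^3=e^{iy}\}$, which is $S^1\times\widehat{\sigma_1\sigma_2}$. By Lemma~\ref{low}(i) the complement of $\Nn(T)$ is $W$, so this diffeomorphism extends over it. Now apply Lemma~\ref{braids}.
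\QED

\section{Counting tori in families}

This section contains the proof of Theorem~\ref{main}(i). We first show that two-dimensional families of rational surfaces come from one compact parameter space. We then count knotted tori in such families.

\subsection{Reduced families}\label{ss:fam}

A {\em family} over a compact manifold $B$ is a smooth bundle with fiber $M_k$, whose structure group acts trivially on homology, together with smoothly varying symplectic forms on the fibers. Their classes may vary. The family is {\em reduced} if all these classes are reduced. For $k\le2$ this means that the $\la_i$ are positive and nonincreasing, with sum less than $\la_0$. A {\em deformation} is a reduced family over $B\times[0,1]$. By Moser's theorem, a family over the circle with constant class $u$ has a monodromy in $\Ga_u$.

In a reduced family with $k\ge3$, the class $E_k$ has least area among the exceptional classes \cite{KK}. It is therefore represented by a unique embedded sphere for every tame $J$ \cite{P}. So we can blow it down in all the fibers, uniquely up to homotopy. The result is a reduced family with fiber $M_{k-1}$ and with a ball of capacity $\la_k$ in each fiber. Blowing up these balls recovers the original family \cite{MP,LP}.

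When $k\le2$ and $\dim B\le2$, the class $E_k$ is embedded for every member of a generic family of tame structures. Indeed, a degenerate representative would consist of a multiple of a special sphere with $c_1=0$, together with a simple sphere with $c_1=1$. As $K^\perp$ is negative definite, the special sphere would have square $-2$. This forces $k=2$ and its class to be $E_1-E_2$. The other sphere would then have square less than $-1$, contrary to Lemma~\ref{neg}.

\begin{lemma}\label{univ}
For each $k$ there is a reduced family $\Mm_k$ over a closed simply connected manifold $Y_k$ with the following property. Every reduced family with fiber $M_k$ over a base of dimension at most two can be deformed to a pullback of $\Mm_k$.
\end{lemma}

\proof{}
By Gromov's theorem, $\mathrm{Symp}(\CP^2)\simeq PU(3)$. Let $Y_0$ be a closed manifold with a $3$-connected map to $BPU(3)$, and let $\Mm_0$ be the associated $\CP^2$-bundle.

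Inductively, let $Y_k$ be the total space of $\Mm_{k-1}$. It is closed and simply connected. The pullback of $\Mm_{k-1}$ to $Y_k$ has a diagonal section. Define $\Mm_k$ by blowing up sufficiently small balls centered on this section.

Given a reduced family with fiber $M_k$, blow down $E_k$. The centers of the balls form a section. Deform the blown down family to a pullback of $\Mm_{k-1}$, and extend the section over the deformation. Shrinking the balls deforms the original family through reduced families. Sufficiently small balls centered on a given section exist over any compact base, and any two choices are isotopic after shrinking. So we can blow up along the whole deformation. At its end the section defines a map $B\to Y_k$, and the family is the pullback of $\Mm_k$.
\QED

In particular, every reduced family over the circle extends to a reduced family over the disc.

\subsection{Compactness}

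For the rest of this section, until the final step, the fiber is $M_{10}$. Write $E=E_{10}$ and
$$
A=A_3=3F-E .
$$
A holomorphic map from a torus in the class $A$ is simple, since $A$ is primitive. It is embedded by adjunction, and has index $-2$. Its image $C$ meets the holomorphic sphere in the class $E$ once, transversally. So $C$ blows down smoothly to a torus $T\subset M_9$, and we put $s(C)=s(T)$. This number is locally constant on the moduli space.

Consider a reduced family over an oriented base $B$ of dimension at most $3$. A generic family $J_b$ of tame structures is {\em admissible} if one of the following conditions holds.
\begin{itemize}
\item[(a)] Each $J_b$ is the blow-up of a tame structure on the blown down fiber that is standard near the ball.
\item[(b)] The class $F-E$ has nonpositive area in every fiber.
\end{itemize}
Families of type (a) exist, because every curve other than the exceptional sphere leaves the standard neighborhood, and so perturbations outside it give transversality. Any two of them are joined by one of type (a) over $B\times[0,1]$ when $\dim B=2$.

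\begin{prop}\label{compact}
For an admissible family, the space of pairs $(b,C)$, where $C$ is a $J_b$-holomorphic torus in the class $A$ with $s(C)>3$, is a compact oriented manifold of dimension $\dim B-2$.
\end{prop}

\proof{}
Genericity makes it a manifold, with the usual determinant line orientation. Let $(b_j,C_j)$ be a sequence in it. A subsequence converges to a $J_b$-holomorphic stable map of genus one in the class $A$.

Every simple sphere has $c_1\ge0$, and every simple torus has $c_1\ge-1$. Since $c_1(A)=-1$, some component is an $m$-fold unbranched cover of a simple torus $C'$ with $c_1(C')=-1$. This is the special curve of $J_b$. The other nonconstant components therefore cover simple spheres $S$ with $c_1(S)\ge1$.

We have $F=-K+E$, and $E$ is represented by an embedded sphere. Hence
$$
F\cdot S=c_1(S)+E\cdot S\ge0,
$$
with equality only if $S=E$. Also $F\cdot C'=E\cdot C'-1$.

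We claim that $E\cdot C'\ge1$. Otherwise $E\cdot C'=0$ and $F\cdot C'=-1$. By the light cone lemma $C'$ then has negative square, so it is an embedded torus of square $-1$. It is disjoint from $E$ and survives in the blow-down $M_9$. This contradicts Lemma~\ref{classes}.

Thus $F$ is nonnegative on every component. As $F\cdot A=0$, all the sphere components cover $E$. Comparing Chern numbers gives $A=mC'+(m-1)E$, that is,
$$
3F=m(C'+E).
$$
If $m=1$, the limit is an embedded torus and the convergence is smooth, as required. Otherwise $m=3$ and $C'=F-E$. This is impossible in case (b).

In case (a), blow down $E$. The curves $C_j$ become embedded holomorphic tori $T_j\subset M_9$, and $C'$ becomes an embedded torus $T$ in the class $F$. Away from finitely many points, the parametrizations of $T_j$ converge to a triple cover of $T$. This cover carries the entire class $3F$, so no energy is lost and the convergence is smooth everywhere. By Proposition~\ref{triple}, $s(C_j)=3$ for large $j$. This is a contradiction.
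\QED

\subsection{The linking homomorphism}

Let $\Mm$ be a reduced family over a compact oriented surface $B$, and suppose that $A$ has nonpositive area over $\partial B$. Then no curve in the class $A$ lies over the boundary. For an admissible family of type (a), define
$$
Q(\Mm)=\sum_{(b,C):\ s(C)>3}\pm\,e_{s(C)}\ \in\ \bigoplus_{s>3}\Z e_s .
$$
Apply Proposition~\ref{compact} to three-dimensional bases. It shows that $Q(\Mm)$ is independent of choices, and that on closed surfaces it is invariant under cobordism of reduced families. It also shows that, if (b) holds, any generic family of tame structures computes $Q(\Mm)$.

\begin{lemma}\label{fg}
The values of $Q$ on families over closed surfaces lie in a finitely generated subgroup $\Lambda$.
\end{lemma}

\proof{}
By Lemma~\ref{univ}, each such family can be deformed to the pullback of $\Mm_{10}$ by a map $B\to Y_{10}$. By cobordism invariance, $Q$ is given by a homomorphism on the oriented bordism group $\Omega_2(Y_{10})=H_2(Y_{10};\Z)$. This group is finitely generated.
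\QED

Now suppose that $u$ is reduced and $\la_{10}\ge3\de$, so that $u\cdot A\le0$. Given $\phi\in G_u$, extend its mapping torus to a reduced family $\Mm$ over the disc, and put
$$
\ell(\phi)=Q(\Mm)\bmod\Lambda .
$$
Two extensions glue to a family over a closed surface, so $\ell$ is well defined. A family with constant class $u$ has no curves in the class $A$. Applying this to cylinders and pairs of pants shows that $\ell$ is a homomorphism on $\Ga_u$.

\begin{prop}\label{realize}
If $s=s(T_\beta)>3$, then $e_s$ lies in the image of $\ell$.
\end{prop}

\proof{}
Blow up $E(1)$ at a small ball that meets $T_\beta$ in a complex linear disc. The proper transform is a symplectic torus in the class $A$. Choose a tame structure on $M_{10}$ that makes both this torus and the exceptional sphere holomorphic.

The normal operator of the torus is injective, since the normal bundle has degree $-1$, and it has index $-2$. So the structure extends to a two-parameter family in which the torus is a regular point of the parametrized moduli space. After a small perturbation we obtain a generic family $J_b$, and a parameter $b_0$ whose special curve $C$ is a torus in the class $A$ with $s(C)=s$.

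Let $u_1=(\la_0\,|\,\la_1,\dots,\la_9,\de)$. This class is reduced and has positive square, and
$$
u_1\cdot A=2\de>0,\qquad u_1\cdot(F-E)=0 .
$$
By Corollary~\ref{tame}, some form $\omega_1$ in the class $u_1$ tames $J_{b_0}$. It then tames $J_b$ for all $b$ in a disc $D$ about $b_0$. By case (b) of Proposition~\ref{compact}, we may shrink $D$ so that $(b_0,C)$ is the only pair counted over it. We may also assume that no special curve lies over $\partial D$.

By Corollary~\ref{tame} again, $u$ tames $J_b$ for $b\in\partial D$, and hence for $b$ in a thin collar of $\partial D$. On this collar interpolate linearly from $\omega_1$ to taming forms in the class $u$. We get a family $\Mm$ over $D$ whose forms tame the $J_b$, and whose classes lie on the segment from $u_1$ to $u$. It is reduced and satisfies (b). Hence $Q(\Mm)=\pm e_s$. The monodromy $\phi$ around $\partial D$ therefore has $\ell(\phi)=\pm e_s$.
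\QED

\proof{ of Theorem \ref{main}(i)}
First let $n=10$. By Lemma~\ref{braids}, the numbers $s(T_\beta)$ form an infinite set. Discard those that are at most $3$, and the finitely many that occur in elements of $\Lambda$. Projecting $\ell$ to the remaining coordinates gives a surjection $\Ga_u\to\Z^\infty$.

For $n>10$, let $\bar u=(\la_0\,|\,\la_1,\dots,\la_{n-1})$. Blowing down $E_n$ in families, as in \S\ref{ss:fam}, defines a homomorphism $\Ga_u\to\Ga_{\bar u}$. The space of symplectic embeddings of a ball in $M_{n-1}$ is connected \cite{M}. So every element of $\Ga_{\bar u}$ has a representative that is the identity near the ball, and the homomorphism is onto. By induction $\Ga_u$ maps onto $\Z^\infty$.

Finally, Lagrangian spheres lie in finitely many homology classes, because $u^\perp$ is negative definite. By Borman--Li--Wu \cite{BLW}, $G_u$ acts transitively on the Lagrangian spheres in each class. So the squared Dehn twists form finitely many conjugacy classes in $\Ga_u$. Discarding finitely many more coordinates makes the homomorphism vanish on all of them.
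\QED

\section{Below the threshold}

We prove Theorem~\ref{main}(ii) and Theorem~\ref{stable} by deforming $u$ to a positive class and recording the strata that appear on the way.

A reduced class $u$ is a nonnegative combination of the classes
$$
H,\quad H-E_1,\quad 2H-E_1-E_2,\quad 3H-E_1-\dots-E_k\quad(3\le k\le n).
$$
Its face records which coefficients vanish. Since $u\cdot F>0$, one of these classes $\varpi$ has $\varpi\cdot F>0$ and occurs with positive coefficient. Such a class has $\varpi^2\ge0$ and $c_1(\varpi)>0$. So for large $t$ the class $u^+=u+t\varpi$ is a positive symplectic class in the same face as $u$. Put
$$
v_\tau=(1-\tau)u^++\tau u,\qquad 0\le\tau\le1 .
$$

The class of a symplectic sphere of square $-2$ is Cremona equivalent to a simple root (see \cite{LW} and \cite[\S2]{LLW}). Up to sign it is therefore a nonnegative combination of simple roots. So the sign of its area is constant on each face.

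Now let $A$ be the class of a symplectic torus of square $-1$. A positive class has $\la_{10}<\de$, so $u^+\cdot A>0$ by Lemma~\ref{classes}. If $u\cdot A\le0$, the same lemma gives $-\la_{10}\le u\cdot A\le0$. Only finitely many classes of square $-1$ satisfy these inequalities, since $u^\perp$ is negative definite. Call $\tau$ a {\em wall} if $v_\tau\cdot A=0$ for some such $A$. There are finitely many walls.

\begin{lemma}\label{wall}
Suppose that $\sigma<\tau$ and that $(\sigma,\tau)$ contains no wall. Then there is a surjection $\Ga_{v_\tau}\to\Ga_{v_\sigma}$. Its kernel is normally generated by one element for each deformation class of symplectic tori $C$ with $C^2=-1$ and $v_\tau\cdot C=0$.
\end{lemma}

\proof{}
Take a family in the class $v_\tau$ over a base of dimension at most two, and choose generic tame structures $J_b$. Each special curve of negative square has positive $v_\tau$-area, and hence positive $v_\sigma$-area. By Corollary~\ref{tame}, the $J_b$ are tamed by a family in the class $v_\sigma$. Applied to circles, cylinders and pairs of pants, this defines the homomorphism. It is onto because over a circle there are no special curves, so that the construction can be reversed.

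Suppose that a loop lies in the kernel. Its structures $J_b$ then extend to a generic family over a disc that is tamed by $v_\sigma$. Call $b$ {\em bad} if $v_\tau$ does not tame $J_b$. Every $J_b$-holomorphic curve has nonnegative $v_\tau$-area. By Corollary~\ref{tame}, $b$ is bad exactly when its special curve is a torus of square $-1$ and $v_\tau$-area zero.

Such tori lie in finitely many classes, and they form a compact set. Indeed, every component of a limit has $v_\tau$-area zero and so covers the special curve, while the class of the limit is primitive. By regularity there are only finitely many bad points. Hence the given element is a product of conjugates of the monodromies around small circles enclosing them. These monodromies are the elliptic twists of \cite{ShS}.

It remains to see that such a monodromy depends, up to conjugacy and inversion, only on the deformation class of the torus. Given a deformation $C_\theta$, choose tame structures $J_\theta$ that make it holomorphic. Extend them to a generic family over $D^2\times[0,1]$ that agrees with the two given discs at the ends. After this perturbation we may assume that the tori $C_\theta$ lie over the axis $\{0\}\times[0,1]$.

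The torus $C_\theta$ is the special curve of $J_\theta$, so $v_\sigma$ tames the family near the axis. By the compactness just proved and regularity, the only bad points near the axis lie on it. A thin cylinder around the axis is therefore tamed by $v_\tau$, and it conjugates the two monodromies.
\QED

\proof{ of Theorem \ref{stable}}
If $\la_{10}<\de$, Lemma~\ref{classes} shows that there are no walls. So Lemma~\ref{wall} gives $\Ga_u\cong\Ga_{u^+}$.
\QED

\proof{ of Theorem \ref{main}(ii)}
If $\la_{10}<3\de$, every torus class with $u\cdot A\le0$ is Cremona equivalent to $A_1$ or $A_2$, by Lemma~\ref{classes}. By Lemma~\ref{low}(ii), only finitely many deformation classes of tori occur at each wall. So Lemma~\ref{wall} gives a finite chain of surjections from $\Ga_u$ to $\Ga_{u^+}$, each with normally finitely generated kernel.

The group $\Ga_{u^+}$ is generated by squared Dehn twists \cite{LLW}, and these form finitely many conjugacy classes \cite{BLW}. Hence $\Ga_u$ is the normal closure of finitely many elements.
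\QED

\section{Relation with embeddings and complex moduli}

\proof{ of Corollary \ref{conseq}}
(i) A subgroup of finite index in a finitely generated group is finitely generated, and $\Ga_u$ is not. By Lemma~\ref{univ}, the mapping torus of any $\phi\in G_u$ extends over the disc. So $\phi$ is smoothly isotopic to the identity.

(ii) By (i) and Moser's fibration, the fundamental group of the space of symplectic forms in the class $u$ maps onto $\Ga_u$. Next, blowing up a loop of ball embeddings gives a family over the circle, and hence an element of $\Ga_u$. Every element arises in this way. Indeed, for generic structures on a family over the circle, all the $E_i$ are represented by disjoint embedded spheres. Blowing them down gives a bundle of projective planes containing balls. Since $\mathrm{Symp}(\CP^2)$ and $U(2)$ are connected, this is a loop of embeddings.

(iii) Ampleness is a Zariski open condition. So $U$ is a quasi-projective variety, and $\pi_1(U)$ is finitely generated. The normal closure of its image in $\Ga_u$ therefore has finite rank in $\Z^\infty$.

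For the example, blow up nine very general points. The class $v=H+27F$ is ample, and $v^2=163$. Let $C$ be an irreducible curve of multiplicity $m\ge1$ at a very general tenth point.

If $m=1$, then $v\cdot C\ge27$, because the cubic through the nine points is the only curve orthogonal to $F$. If $m\ge2$, then $C^2\ge m(m-1)$ by Ein--Lazarsfeld \cite{EL}. The Hodge index theorem then gives
$$
v\cdot C\ge\sqrt{163\,m(m-1)}>9m .
$$
So $u=v-9E_{10}=(82\,|\,27,\dots,27,9)$ is positive on all curves and has positive square. It is ample by Nakai's criterion. For this class $\de=3$ and $\la_{10}=3\de$.
\QED

\end{document}
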